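# Min–max minimal surfaces in spaces with curvature bounded above

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the full Sacks–Uhlenbeck theorem for compact locally CAT(κ) spaces: if πₖ(X) ≠ 0 for some k ≥ 2, then X contains a nonconstant conformal harmonic 2-sphere. More generally, for families of surfaces of any genus and with any number of parameters, the min–max width equals the total area of finitely many closed minimal surfaces. The proof uses no Euler–Lagrange equation and also covers Finsler manifolds. We deduce a sharp lower bound, with rigidity, for the 2-dilation of essential maps from spheres to locally CAT(1) spaces. We also show that the width identity, for locally energy minimizing surfaces, fails for a C¹ Riemannian metric on S³.

## 1. Introduction

### Previous results

Sacks and Uhlenbeck [SU] proved that a closed Riemannian manifold with $\pi_k\neq0$ for some $k\ge2$ contains a nonconstant harmonic 2-sphere. When $\pi_2=0$, this sphere is in general unstable and must be found by min–max. For smooth targets, min–max values are sums of areas of minimal surfaces. This is due to Jost [J] and Colding–Minicozzi [CM] for spheres, and to Zhou [Z], Rivière [Ri] and Pigati–Rivière [PR] in higher genus.

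For singular targets, the known existence results concern a single homotopy class of maps from a surface.

- Breiner, Fraser, Huang, Mese, Sargent and Zhang [B2] showed that a finite energy map from a closed surface to a compact locally CAT(1) space is homotopic to a harmonic map, or else the space contains a conformal harmonic sphere.
- Breiner and Lakzian [BL] proved the energy identity and the no-neck property for sequences of harmonic maps into such spaces.
- Meier, Vikman and Wenger [MVW] found energy minimizing spheres when $\pi_2\ne0$, in a large class of compact spaces with a local quadratic isoperimetric inequality.

None of these results guarantees a sphere when $\pi_2=0$. The first open question of [MVW] asks under what conditions a compact metric space with a nontrivial higher homotopy group contains a harmonic 2-sphere. We show that an upper curvature bound suffices.

### Definitions

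For a seminorm $s$ on a Euclidean plane, let $e(s)$ be the mean of $s^2$ over the unit circle, and put
$$J(s)=\inf_{T\in SL_2(\mathbb R)}e(s\circ T).$$
A Sobolev map $u$ from a Riemannian surface $(S,g)$ to a metric space has, almost everywhere, a metric differential $s_u$, which is a seminorm. Write $e(u)=e(s_u)$, $J(u)=J(s_u)$, and
$$E(u,g)=\int e(u)\,dA_g,\qquad A(u)=\int J(u)\,dA_g .$$
Thus $E$ is half the Korevaar–Schoen energy, $A$ is independent of $g$, and $A\le E$. We call $u$ *conformal* if $e(u)=J(u)$ a.e. For locally CAT(κ) targets, $s_u^2$ is a quadratic form [LW], so area and conformality have their usual meaning.

A continuous Sobolev map is *harmonic* if every point lies in an open disc on which the map minimizes energy among all Sobolev maps with the same trace. A *minimal surface* is a conformal harmonic map from a closed Riemann surface.

We work with the *semiconvex* spaces of Definition 2.1. They include all compact geodesic locally CAT(κ) spaces and all closed connected Finsler manifolds (smooth, reversible and strongly convex).

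### New results

**Theorem A.** *Let $X$ be semiconvex. If $\pi_k(X)\ne0$ for some $k\ge2$, there is a nonconstant conformal harmonic map $S^2\to X$.*

Let $\Sigma$ be a closed connected oriented surface of genus $\gamma$. Let $P$ be a compact polyhedron and $Q\subset P$ a possibly empty subpolyhedron. Fix a Lipschitz map $F^0:P\times\Sigma\to X$, and let $\Pi$ be the set of Lipschitz maps homotopic to it relative to $Q\times\Sigma$. Write $F_p=F(p,\cdot)$.

We assume that $q\mapsto J(F^0_q)\in L^\infty(\Sigma)$ is continuous on $Q$. This is automatic if $Q$ is finite or the boundary slices have zero area. Put
$$W=\inf_{F\in\Pi}\ \sup_{p\in P}A(F_p),\qquad W_Q=\max_{q\in Q}A(F^0_q),\qquad W_\emptyset=0 .$$

**Theorem B.** *Let $X$ be semiconvex and suppose $W>W_Q$. There are finitely many nonconstant minimal surfaces $v_i:S_i\to X$, with $\sum_i\operatorname{genus}(S_i)\le\gamma$, such that*
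$$W=\sum_iA(v_i).$$
*Moreover, there are slices $u_n$ of a minimizing sequence in $\Pi$ whose area measures $(u_n)_*(J(u_n)dA)$ converge weakly to the sum of the area measures of the $v_i$.*

The maps we obtain are Hölder continuous. For locally CAT(κ) targets they are Lipschitz by [B1].

The *2-dilation* of a Lipschitz map $f$ on the unit sphere $S^k$ is the least $D$ such that $A(f|_S)\le D\operatorname{Area}(S)$ for all smooth surfaces $S\subset S^k$.

**Theorem C.** *Let $X$ be a compact geodesic locally CAT(1) space, and let $k\ge2$. A Lipschitz map $S^k\to X$ that is not null-homotopic has 2-dilation at least $1$. If equality holds, there is a locally isometric map from the unit 2-sphere to $X$.*

For maps between round spheres, the inequality was conjectured by Gromov and proved by Tsui and Wang [TW]. See [LTW] for smooth extensions and rigidity.

**Theorem D.** *There is a $C^1$ Riemannian metric on $S^3$ for which the standard sweepout by 2-spheres has width in $(0,4\pi]$, but no nonconstant harmonic map from $S^2$ has energy at most $5\pi$.*

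Here harmonic means locally energy minimizing, as above and in [B2, BL, MVW]. So Theorem B is false under the hypotheses of [MVW]. We do not decide whether Theorem A holds under those hypotheses.

### Method

There are three main steps.

1. Random rounding of the parameter makes the slices of a family almost conformal (§3).
2. The energy is semiconvex for the *uniform* distance. This forces a nearly optimal family to contain an almost critical slice (§4).
3. A disc of small energy is uniformly close to a map that factors through a tree. If the disc is conformal, the tree map saves a definite fraction of the energy. This yields a Faber–Krahn inequality (§5), from which we derive strong convergence, regularity, local minimality and the vanishing of neck energy.

Almost conformal sweepouts and an energy convexity inequality resembling (P2) below appear in [CM]. Approximating a surface by the tree of a distance function goes back to Gromov [Gr]. Our Faber–Krahn inequality plays the role that the isoperimetric inequality plays in [BL].

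## 2. Preliminaries

We use the standard theory of Sobolev maps into a compact metric space [KS, HKST, LW]: Rellich compactness, lower semicontinuity of energy, the Poincaré inequality, gluing along traces, and the a.e. metric differentiability of Lipschitz maps. For a dense sequence $(q_i)$ in $X$,
$$s_u(\xi)=\sup_i|\partial_\xi\, d(q_i,u)|\quad\text{a.e.}\tag{1}$$
We also use that points of a surface have zero capacity: there are cutoff functions equal to $1$ near a given point, with arbitrarily small support and Dirichlet integral. If two domain metrics agree up to a factor $1+\varepsilon$, the corresponding energy densities agree up to a factor $1+O(\varepsilon)$. We write $E(u,U)$ for the energy on a set $U$ when the conformal structure is understood.

Put $|s|=\max_{|\xi|=1}s(\xi)$. A seminorm $s$ dominates $|\ell|$ for some linear form $\ell$ of norm $|s|$. Hence $e(s)\ge\frac12|s|^2$, and equality forces $s=|\ell|$ and $J(s)=0$.

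The function $J$ is continuous. At norms this follows from monotonicity and homogeneity. At degenerate seminorms, $J$ vanishes and is upper semicontinuous. By compactness of $\{e=1\}$, there is therefore $\beta\in(0,1)$ with
$$\tfrac12|s|^2\le(1-\beta)e(s)+\big(e(s)-J(s)\big)\quad\text{for all }s.\tag{2}$$

**Definition 2.1.** A compact geodesic space $(X,d)$ is *semiconvex* if there are constants $\rho,c,C>0$, a metric $\bar d$ bi-Lipschitz equivalent to $d$, and points $[x,y]_t\in X$, defined for $d(x,y)\le3\rho$ and $t\in[0,1]$, with the following properties.

**(S1)** $[x,y]_0=x$, $[x,y]_1=y$, and $d([x,y]_s,[x,y]_t)\le C|s-t|\,d(x,y)$.

**(S2)** If $\ell=d(x,y)$, $a=d(x,x')$ and $b=d(y,y')$ are at most $\rho$, then
$$d([x,y]_t,[x',y']_t)^2\le(1-t)a^2+tb^2+t(1-t)\Big(C(\ell+a+b)^2a^2-c\big(\bar d(x,y)-\bar d(x',y')\big)^2\Big).$$

In particular, $[x,y]_t$ is jointly Lipschitz on $\{d(x,y)\le\rho\}$, and uniformly close continuous maps into $X$ are homotopic.

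**Lemma 2.2.** *Closed connected Finsler manifolds and compact geodesic locally CAT(κ) spaces are semiconvex.*

*Proof.* Embed the Finsler manifold in a Euclidean space, with nearest point projection $\pi$. Put $[x,y]_t=\pi((1-t)x+ty)$ and $\bar d(x,y)=|x-y|$. Then (S1) is clear. For $z$ near $X$, let
$$G(z,\xi)=\|D\pi_z\xi\|_{\pi(z)}^2+|\xi-D\pi_z\xi|^2,$$
where $\|\cdot\|$ is the Finsler norm. This function is locally $C^{1,1}$ and uniformly convex in $\xi$, with $|G_{z\xi}|\le C|\xi|$ and $|G_{zz}|\le C|\xi|^2$. So its Hessian is at least $c|\dot\xi|^2-C|\xi|^2|\dot z|^2$.

On the segment $(z_t,\xi_t)$ from $(x,\xi)$ to $(y,\zeta)$ we have $|\xi_t|^2\le2|\xi|^2+2|\xi-\zeta|^2$. For small $|x-y|$ it follows, with new constants, that
$$G(z_t,\xi_t)\le(1-t)G(x,\xi)+tG(y,\zeta)+t(1-t)\big(C|x-y|^2|\xi|^2-c|\xi-\zeta|^2\big).$$
Apply this to the positions and velocities of constant speed shortest paths $x(r)$ from $x$ to $x'$ and $y(r)$ from $y$ to $y'$, where $r\in[0,1]$. The left side bounds the squared speed of $r\mapsto[x(r),y(r)]_t$. Integrating in $r$ and using $\int|\dot x-\dot y|^2\ge(|x-y|-|x'-y'|)^2$ gives (S2).

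For the unit sphere in $\mathbb R^3$, the point $[x,y]_t$ lies on the geodesic from $x$ to $y$, at a distance from $x$ that depends only on $t$ and $d(x,y)$. There (S2) also holds with $\bar d=d$, after decreasing $c$.

In a locally CAT(κ) space, rescale so that $\kappa\le1$, and define $[x,y]_t$ by the same rule. Reshetnyak's majorization theorem [Re] gives, for a small geodesic quadrilateral $xyy'x'$, a convex spherical quadrilateral with the same side lengths and a 1-Lipschitz map from it to $X$ taking sides isometrically to sides. So (S2), with $\bar d=d$, follows from the spherical case. ∎

In the rest of §2 and in §§3–8, $X$ is semiconvex.

**Blending.** Given points $y_0,\dots,y_k$ and weights $t_1,\dots,t_k\in[0,1]$, put
$$z_0=y_0,\qquad z_i=[z_{i-1},y_i]_{t_i},$$
with $z_i=z_{i-1}$ if $t_i=0$. We call $z_k$ the *blend*. Suppose that at most $N$ weights are nonzero, and that the corresponding points lie within $r$ of $y_0$, where $r$ is small in terms of $N$. By induction:

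- all $z_i$ are defined and lie within $C_Nr$ of $y_0$;
- changing those $N$ weights by at most $h$ moves the blend by at most $C_Nrh$;
- if some weight equals $1$, the blend does not depend on $y_0$.

**Lemma 2.3.** (a) *Embed $X$ isometrically in a Banach space. Let $H$ be a continuous map from a compact polyhedron $Y$ into the open $\varepsilon$-neighbourhood of $X$, where $\varepsilon$ is small in terms of $X$ and $\dim Y$. Then there is a Lipschitz map $Y\to X$ within $C\varepsilon$ of $H$, where $C=C(X,\dim Y)$.*

(b) *Let $\Omega$ be a surface, $w\in W^{1,2}(\Omega,X)$ and $\Omega'\Subset\Omega$. There are locally Lipschitz maps $w_k:\Omega'\to X$ with $|\{w_k\ne w\}|\to0$ and $\int_{\{w_k\ne w\}}e(w_k)\to0$.*

*Proof.* (a) Take a finite open cover of $Y$ of multiplicity at most $\dim Y+1$, such that on the $i$-th set $H$ is within $\varepsilon$ of a point $y_i\in X$. Blend the $y_i$, using subordinate Lipschitz weights with $\max_it_i\equiv1$.

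(b) Fix $\Omega'\Subset\Omega''\Subset\Omega$. Truncating the maximal function of $|s_w|$ gives compact sets $G_k$ on which $w$ is $k$-Lipschitz, with $k^2|\Omega''\setminus G_k|\to0$ (see [HKST]). As $\Omega$ has dimension two, $k\operatorname{dist}(\cdot,G_k)\to0$ uniformly on $\Omega'$.

Cover $\Omega'\setminus G_k$ by Whitney discs $B_i$ of radii $r_i$, whose doubles have bounded overlap. Take $C/r_i$-Lipschitz weights equal to $1$ on $B_i$ and supported in $2B_i$. Let $y_i$ be the value of $w$ at a point of $G_k$ nearest to $B_i$. The $y_i$ with nonzero weight at $x$ are within $Ck\operatorname{dist}(x,G_k)$ of each other, so they can be blended.

The blend is locally $Ck$-Lipschitz, and its value at $x$ is within $Ck\operatorname{dist}(x,x')$ of $w(x')$ for every $x'\in G_k$. It therefore extends $w|_{G_k}$ to a locally $Ck$-Lipschitz map $w_k$, which has the required properties. ∎

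## 3. Almost conformal families

The metric differential of $F_p$ need not depend continuously on $p$, so the slices cannot be uniformized directly.

**Lemma 3.1.** *Let $F\in\Pi$, $a=\sup_pA(F_p)$ and $\varepsilon>0$. There are $u\in\Pi$, $r>0$, and smooth metrics $g_p$ on $\Sigma$, continuous in $p$ for the uniform topology, such that:*

1. *$A(u_p)\le a+\varepsilon$ for all $p$;*
2. *$E(u_p,g_p)\le A(u_p)+\varepsilon$ if $\operatorname{dist}(p,Q)\ge r$;*
3. *$A(u_p)\le W_Q+\varepsilon$ if $\operatorname{dist}(p,Q)\le2r$.*

*If each $F^0_q$, $q\in Q$, is a constant map, then the slices in item 3 also have images of diameter at most $\varepsilon$.*

*Proof.* Let $P\subset\mathbb R^m$. Using regular neighbourhoods, choose a Lipschitz map $\varpi$ from a neighbourhood $\mathcal U$ of $P$ to $P$, such that $\varpi|_P$ is homotopic to the identity relative to $Q$, and $\varpi$ sends the $3r$-neighbourhood of $Q$ into $Q$ for some $r>0$. Replace $F_p$ by $F_{\varpi(p)}$, for $p\in\mathcal U$. Fix a metric $g_0$ of area $1$ on $\Sigma$, and let $L$ be the Lipschitz constant of $F$.

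By compactness and the continuity of $J$, there is $\Lambda=\Lambda(L,\varepsilon)$ with the following property. Each seminorm with $|s|\le L$ has energy less than $J(s)+\varepsilon/4$ for one of finitely many inner products of determinant one, with eigenvalues in $[\Lambda^{-1},\Lambda]$.

We will choose $b>0$ small in terms of $L,\Lambda,\varepsilon$, and then $N$ large. Put $\tau=N^{-2}$.

*Cells.* Take a regular triangulation of $\Sigma$ of mesh comparable to $N^{-1/2}$, and shrink each triangle by about $1/N$. This gives cells $\Sigma_j$ with $|\Sigma_j|\le1/N$ and total area $1-o(1)$. It also gives disjointly supported $CN$-Lipschitz smooth cutoffs $\zeta_j$ with $\zeta_j=1$ on $\Sigma_j$.

For each $q\in\mathcal U$, select the inner products above measurably for the map $F_q$, and approximate by smooth metrics. By dominated convergence we obtain a smooth metric $g^q$ with $\Lambda^{-1}g_0\le g^q\le\Lambda g_0$ and
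$$E(F_q|_{\Sigma_j},g^q)\le A(F_q|_{\Sigma_j})+\tfrac\varepsilon2|\Sigma_j|\quad\text{for all }j.\tag{3}$$

*Rounding.* By smoothing the nearest lattice point map, choose Lipschitz maps $R:\mathbb R^m\to\mathbb R^m$ and $\omega:\mathbb R^m\to[0,1]$ such that $R-\mathrm{id}$ and $\omega$ are $\mathbb Z^m$-periodic, $\omega$ has mean at most $b$, and $R$ is locally constant on $\{\omega<1\}$. Let $\xi_j$ be independent and uniformly distributed in $[0,1]^m$. Put
$$R_j(p)=\tau\big(R(p/\tau+\xi_j)-\xi_j\big),\qquad\omega_j(p)=\omega(p/\tau+\xi_j).$$
Then $|R_j(p)-p|\le C\tau$. Consider
$$Y(p)=\sum_j(1-\omega_j(p))\,A(F_{R_j(p)}|_{\Sigma_j}),\qquad Z(p)=\sum_j\omega_j(p)|\Sigma_j|.$$

For fixed $p$, all the $R_j(p)$ have the same distribution, so $\mathbb E\,Y(p)\le a$. Also $\mathbb E\,Z(p)\le b$. In each sum the terms are independent and bounded by $C|\Sigma_j|$, and $\sum|\Sigma_j|^2\le1/N$. By Hoeffding's inequality, each sum exceeds its mean by $b/2$ with probability at most $e^{-c'b^2N}$, where $c'=c'(L)>0$.

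Both sums are $O(1/\tau)$-Lipschitz in $p$, because $R_j$ changes only where $\omega_j=1$. A $\tau^2$-net of $P$ has size polynomial in $N$. So for large $N$ we can fix the $\xi_j$ so that
$$Y\le a+b,\qquad Z\le2b\qquad\text{on all of }P.$$

*The new family.* Let $\alpha:P\to[0,1]$ be Lipschitz, equal to $0$ on $Q$ and to $1$ where $\operatorname{dist}(p,Q)\ge r$. Define
$$u_p(x)=F\Big(p+\alpha(p)\sum_j\zeta_j(x)(R_j(p)-p),\ x\Big),$$
$$g_p=g_0+\sum_j\zeta_j\,(1-\omega_j(p))\,(g^{R_j(p)}-g_0).$$
Then $u\in\Pi$, and each $u_p$ is $2L$-Lipschitz for large $N$. The metrics $g_p$ are continuous in $p$ and lie between $\Lambda^{-1}g_0$ and $\Lambda g_0$. Hence the complement of the cells contributes $o(1)$ to area and energy.

If $\alpha(p)=1$, then $u_p=F_{R_j(p)}$ on $\Sigma_j$. Using (3), we get
$$A(u_p)\le Y(p)+L^2Z(p)+o(1),$$
$$E(u_p,g_p)\le A(u_p)+\tfrac\varepsilon2+C(L,\Lambda)Z(p)+o(1).$$
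This proves items 1 and 2 for these $p$.

If $\operatorname{dist}(p,Q)\le2r$, then on each cell $u_p$ equals some $F^0_q$, with $q\in Q$ within $C\tau$ of $\varpi(p)$. The continuity assumption on $Q$ gives $A(u_p)\le W_Q+o(1)$. This proves item 3, and also the rest of item 1 because $W_Q\le a$. The last assertion holds since $u_p$ is uniformly within $C\tau$ of $F_p$. ∎

## 4. An almost critical slice

Write $d_\infty$ for the uniform distance between maps.

**Proposition 4.1.** *Suppose $W>W_Q$. There is $K>0$ such that for every $\varepsilon>0$ there are a family $u\in\Pi$ with $\sup_qA(u_q)\le W+\varepsilon$, a parameter $p$, and a smooth metric $g$ with $E(u_p,g)\le A(u_p)+\varepsilon$ and*
$$E(w,g)+K\,d_\infty(u_p,w)^2\ge W\quad\text{for every Lipschitz }w:\Sigma\to X.\tag{4}$$

*Proof.* We may assume $2\varepsilon<\min(1,W-W_Q)$. Apply Lemma 3.1, with $\varepsilon/2$, to a family whose areas are at most $W+\varepsilon/2$. Let $H=\{\operatorname{dist}(\cdot,Q)\ge2r\}$. Suppose that (4), with $g=g_p$, fails at every $p\in H$.

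By continuity and compactness, $H$ is covered by finitely many open sets $U_i\subset\{\operatorname{dist}(\cdot,Q)>r\}$, with Lipschitz maps $w_i$, numbers $r_i>0$ and a number $W'<W$, such that
$$d_\infty(u_p,w_i)\le r_i,\qquad E(w_i,g_p)+Kr_i^2\le W'\qquad(p\in U_i).$$
Refine the cover so that its multiplicity is at most $\dim P+1$, and order it so that $r_1\le r_2\le\cdots$. Choose Lipschitz weights $t_i:P\to[0,1]$ supported in $U_i$, with $\max_it_i=1$ on $H$. Blend:
$$v^0_p=u_p,\qquad v^i_p=[v^{i-1}_p,w_i]_{t_i(p)}.$$
Since $r_i^2\le W/K$, this is defined when $K$ is large. The final family $v$ belongs to $\Pi$, as one sees by scaling the weights to zero.

The ordering gives $d_\infty(v^{i-1}_p,w_i)\le Cr_i$ for $p\in U_i$, with $C=C(X,\dim P)$. By (S2), with all energies taken in $g_p$,
$$E(v^i_p)\le(1-t_i)E(v^{i-1}_p)+t_i\big(E(w_i)+C'r_i^2E(v_p^{i-1})\big),$$
where $C'=C'(X,\dim P)$. Take $K\ge C'(W+1)$. By induction, wherever $\operatorname{dist}(p,Q)>r$, all these energies are at most $W+1$, and
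$$E(v^i_p)\le(1-t_i)E(v^{i-1}_p)+t_iW'.$$

On $H$ some weight equals $1$, so $A(v_p)\le W'$. Where $r<\operatorname{dist}(p,Q)<2r$, we get $A(v_p)\le\max(W',W_Q+2\varepsilon)$. Elsewhere $v_p=u_p$ has area at most $W_Q+\varepsilon$. Thus $\sup_pA(v_p)<W$, a contradiction. ∎

**Definition 4.2.** A sequence of locally Lipschitz maps $u_n:\Omega_n\to X$ on Riemann surfaces, with bounded energy, is *almost minimal* if the following hold.

**(P1)** $E(u_n)-A(u_n)\to0$.

**(P2)** Let $\eta_n:\Omega_n\to[0,1]$ be Lipschitz with compact support, and let $w_n$ be Sobolev maps to $X$ defined near $\operatorname{supp}\eta_n$. Suppose that $\int|\nabla\eta_n|^2$ and $E(w_n)$ are bounded. Then, with $\delta_n=\bar d(u_n,w_n)$,
$$\int\eta_n\big(e(u_n)+c_1|\nabla\delta_n|^2\big)\le\int\eta_ne(w_n)+C_1\int\Big(\eta_n\delta_n^2e(u_n)+\delta_n|\nabla\eta_n|\,e(u_n)^{1/2}\Big)+o(1).$$

The constants $c_1,C_1>0$ depend only on $X$ and are fixed in the next proof. All these integrals are bounded and conformally invariant. So almost minimality is preserved by restriction to open subsets, by conformal changes of variable, and by changes of conformal structure whose dilatations tend to $1$.

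**Proposition 4.3.** *The slices $u_n:(\Sigma,g_n)\to X$ given by Proposition 4.1 for $\varepsilon_n\to0$ form an almost minimal sequence, and $E(u_n)\to W$.*

*Proof.* Taking $w=u_n$ in (4) gives $W\le E(u_n)\le W+2\varepsilon_n$. Property (P1) holds by construction. To prove (P2), drop the index $n$, and assume first that $w$ is locally Lipschitz.

Since $|\nabla\delta|^2\le C(e(u)+e(w))$, we can fix $0<c_1\le c/8$ so that
$$B:=e(w)-e(u)-2c_1|\nabla\delta|^2\ge-2e(u).$$
Choose $\rho_1>0$ such that $\bar d\le2\rho_1$ implies $d\le\rho/2$. Let $\psi$ be a Lipschitz cutoff equal to $1$ on $[0,\rho_1]$ and to $0$ on $[2\rho_1,\infty)$. For $0<t\le\frac12$, put
$$\phi=\eta\,\psi(\delta),\qquad\tau=t\phi,\qquad v=[u,w]_\tau,$$
with $v=u$ where $\phi=0$. Then $v$ is Lipschitz on $\Sigma$, and $d_\infty(u,v)\le Ct$.

Apply (S1) and (S2) at a point of differentiability. For every tangent vector $\xi$,
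$$s_v(\xi)\le\Big((1-\tau)s_u(\xi)^2+\tau s_w(\xi)^2+\tau(1-\tau)\big(C\delta^2s_u(\xi)^2-c(\partial_\xi\delta)^2\big)\Big)^{1/2}+C\delta|\partial_\xi\tau|.$$
The square root is at most $Cs_u(\xi)+\sqrt t\,s_w(\xi)$. Squaring and averaging over unit vectors gives
$$e(v)\le e(u)+tI+Ct^{3/2}\big(e(w)+|\nabla\phi|^2\big),$$
where
$$I=\phi B+C\phi\delta^2e(u)+C\delta|\nabla\phi|\,e(u)^{1/2}.$$
By (4), $E(v)\ge E(u)-2\varepsilon-CKt^2$. Taking $t=\sqrt\varepsilon$, we obtain
$$\int I\ge-C(X,K,W)\,\varepsilon^{1/4}\Big(1+E(w)+\int|\nabla\eta|^2\Big).\tag{5}$$

On $\{\delta\le\rho_1\}$ we have $\phi=\eta$ and $\nabla\phi=\nabla\eta$ a.e. On $\{\delta>\rho_1\}$ we have $\phi B\le\eta B+2\eta e(u)$ and $e(u)\le\rho_1^{-2}\delta^2e(u)$. There Young's inequality also gives
$$C\delta|\nabla\phi|\,e(u)^{1/2}\le C\delta|\nabla\eta|\,e(u)^{1/2}+\eta\big(c_1|\nabla\delta|^2+C'e(u)\big).$$
Hence, almost everywhere,
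$$I\le\eta\big(e(w)-e(u)-c_1|\nabla\delta|^2\big)+C_1\big(\eta\delta^2e(u)+\delta|\nabla\eta|\,e(u)^{1/2}\big),$$
with $C_1=C_1(X)$. This proves (P2), with the explicit error term of (5). For fixed $n$, the resulting inequality passes to Sobolev maps $w$ by Lemma 2.3(b). ∎

## 5. Trees and a Faber–Krahn inequality

**Lemma 5.1.** *Let $u$ be a locally Lipschitz map from the open unit disc to $X$, with $E(u)\le m$, where $m>0$. Let $B$ be a smaller closed concentric disc, and let $\theta,\varepsilon\in(0,1)$. There is a Lipschitz map $w:B\to X$ with*
$$d_\infty(u|_B,w)\le10\sqrt{m/\theta},\qquad\int_B\Big(e(w)-\tfrac12(1+\theta)^2|s_u|^2\Big)_+\le\varepsilon .$$

*Proof.* Put $\ell=\sqrt{6m/\theta}$. Let $\varrho$ be the mollification of $|s_u|$ at scale $\tau$, plus the constant $\tau$. Let $d_h$ be the length distance on $B$ of the metric $h=\varrho^2|dz|^2$. For each $q\in X$, the mollification of $d(q,u)$ has gradient at most $\varrho$, and is within $O(\tau)$ of $d(q,u)$, uniformly in $q$. So for small $\tau$,
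$$\int_B\big|\varrho^2-|s_u|^2\big|\le\frac\varepsilon2,\qquad\int_B\varrho^2\le3m,\qquad d(u(x),u(y))\le d_h(x,y)+\frac{\theta\ell}2.$$

Let $f=d_h(0,\cdot)$. By the coarea formula and averaging, there are levels $r_k=r_1+(k-1)\ell$, for $k\in\mathbb Z$ and some $r_1\in(0,\ell)$, such that
$$\mathcal H^1_h(f^{-1}(r_k))\le3m/\ell=\theta\ell/2 .$$

Let $k\ge1$, and let $U$ be a component of $\{f>r_k\}$. A shortest path to $0$ from a point outside $U$ cannot enter $U$, since $f$ decreases along it. So $B\setminus U$ is connected.

The disc is unicoherent: two closed connected sets that cover it have connected intersection. Thus the relative boundary $\partial U=\overline U\cap(B\setminus U)$ is connected. It lies in $f^{-1}(r_k)$, so its $d_h$-diameter is at most $\theta\ell/2$.

Choose one point of $\partial U$, and call it $z_k(x)$ for all $x\in U$. For $k\le0$, put $z_k\equiv0$. Each $z_k$ is constant on the components of $\{f>r_k\}$. Following a shortest path towards $0$ gives
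$$d_h(x,z_k(x))\le f(x)-r_k+\theta\ell/2 .$$
For $k\geq1$, apply this with index $k-1$ at the point $z_k(x)$, which lies in the same component of $\{f>r_{k-1}\}$ as $x$. We get
$$d\big(u(z_{k-1}(x)),u(z_k(x))\big)\le(1+\theta)\ell .$$

For each $k\ge0$ and each component $U$ of $\{f>r_k\}$, choose a constant speed shortest path $\gamma_U:[0,1]\to X$ from $u(z_{k-1})$ to $u(z_k)$. Define
$$w(x)=\gamma_U\big((f(x)-r_k)/\ell\big)\qquad\text{for }x\in U\text{ with }f(x)\le r_{k+1}.$$
The paths match at the levels $r_k$. So every $x$ satisfies $d(w(x),w(y))\le(1+\theta)|f(x)-f(y)|$ for all $y$ near $x$. Hence $w$ is Lipschitz, and
$$e(w)\le\tfrac12(1+\theta)^2|\nabla f|^2\le\tfrac12(1+\theta)^2\varrho^2 .$$
Finally, $u(x)$ and $w(x)$ are both within $(1+\theta)\ell$ of $u(z_k(x))$, and $4\ell\le10\sqrt{m/\theta}$. ∎

**Proposition 5.2.** *There are $\varepsilon_0,C_2>0$, depending only on $X$, with the following property. Let $(u_n)$ be almost minimal on discs, or on cylinders $(0,T_n)\times S^1$, with $\limsup E(u_n)\le m\le\varepsilon_0$. Let $\chi_n$ be uniformly bounded, compactly supported $W^{1,2}$ functions with bounded Dirichlet integrals. In the cylinder case, assume that $\operatorname{supp}\chi_n\subset(1,T_n)\times S^1$. Then*
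$$\int\chi_n^2\,e(u_n)\le C_2\,m\int|\nabla\chi_n|^2+o(1).\tag{6}$$

*Proof.* We may assume $m>0$. By scaling, taking absolute values and approximating, we may also assume that $\chi_n$ is Lipschitz with values in $[0,1]$.

In the cylinder case, choose a circle $\{t\}\times S^1$ with $0<t<1$, on which the restriction $\sigma$ of $u_n$ satisfies $\int|\sigma'|^2\le Cm$. Replace the part of the cylinder to its left by a disc carrying the map
$$re^{i\vartheta}\mapsto[\sigma(0),\sigma(\vartheta)]_{(2r-1)_+}.$$
This map is defined when $\varepsilon_0$ is small, and it has energy at most $Cm$. So in both cases, $u_n$ agrees near $\operatorname{supp}\chi_n$ with a locally Lipschitz map on a conformal disc, of energy at most $Cm$.

Fix $\theta$ with $(1+\theta)^2(1-\beta)\le1-\beta/2$. Lemma 5.1, inequality (2) and (P1) give maps $w_n$ of bounded energy near $\operatorname{supp}\chi_n$, with $\bar d(u_n,w_n)\le C\sqrt m$ and
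$$\int\chi_n^2e(w_n)\le(1-\beta/2)\int\chi_n^2e(u_n)+o(1).$$
Now (P2), with $\eta_n=\chi_n^2$, gives
$$\frac\beta2\int\chi_n^2e(u_n)\le Cm\int\chi_n^2e(u_n)+C\sqrt m\int\chi_n|\nabla\chi_n|\,e(u_n)^{1/2}+o(1).$$
Choose $\varepsilon_0$ with $C\varepsilon_0\le\beta/4$, and apply Young's inequality. ∎

## 6. Limits of almost minimal sequences

**Proposition 6.1.** *Let $S$ be a closed, possibly disconnected, Riemann surface, and let $Z\subset S$ be finite. Let $(u_n)$ be almost minimal on open sets that eventually contain each compact subset of $S\setminus Z$. After passing to a subsequence, $u_n$ converges a.e. to a Hölder continuous minimal surface $u:S\to X$, possibly constant, and*
$$e(u_n)\,dA\rightharpoonup\mu=e(u)\,dA+\sum_jm_j\,\delta_{x_j}\quad\text{on }S\setminus Z,$$
*with finitely many atoms, each of mass $m_j\ge\varepsilon_0$. Away from $Z$ and the atoms, $e(u_n)\to e(u)$ in $L^1_{\rm loc}$.*

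*If $S\setminus Z$ is $\mathbb C$ or $\mathbb R\times S^1$, the total mass of $\mu$ is zero or at least $\varepsilon_0$.*

*Proof.* Pass to a subsequence such that $u_n\to u$ a.e. and the energy measures converge to a measure $\mu$. The limit has finite energy, so $u\in W^{1,2}(S,X)$.

*Step 1: atoms.* Let $U\Subset S\setminus Z$ be a disc or cylinder with $\mu(\overline U)\le\varepsilon_0$. For a fixed Lipschitz $\chi$ supported as in Proposition 5.2, inequality (6) gives
$$\int\chi^2d\mu\le C_2\,\mu(\overline U)\int|\nabla\chi|^2.\tag{7}$$
Since points have zero capacity, $\mu$ has no atom of mass less than $\varepsilon_0$. The last assertion also follows from (7). Indeed, on $\mathbb C$ and on $\mathbb R\times S^1$ there are cutoffs equal to $1$ on any given compact set, with arbitrarily small Dirichlet integral.

Let $\Omega$ be the complement of $Z$ and the atoms.

*Step 2: strong convergence.* Put $\delta_n=\bar d(u_n,u)$. These functions are bounded, tend to zero in $L^2_{\rm loc}$, and have bounded Dirichlet integrals. Fix $\eta\in C_c^\infty(\Omega,[0,1])$ and $0<m\le\varepsilon_0$.

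Cover $\operatorname{supp}\eta$ by finitely many discs $D_i\Subset\Omega$ with $\mu(\overline{D_i})\le m$. Choose $\zeta_i\in C_c^\infty(D_i)$ with $\eta\le\sum\zeta_i^2\le1$. Apply (6) to $\zeta_i\delta_n$ and sum over $i$. The terms containing $\delta_n\nabla\zeta_i$ tend to zero, so
$$\limsup\int\eta\,\delta_n^2e(u_n)\le C_2\,m\,\limsup\int|\nabla\delta_n|^2 .$$
As $m$ is arbitrary, the left side is zero. Now (P2), with $w_n=u$, gives
$$\limsup\int\eta\,e(u_n)\le\int\eta\,e(u).\tag{8}$$

Regard $s_{u_n}$ as a function on the unit circle bundle. By (1), every weak $L^2$ limit of these functions is at least $s_u$. Together with (8), this forces $s_{u_n}\to s_u$ strongly in $L^2_{\rm loc}$ over $\Omega$. Hence $e(u_n)\to e(u)$ in $L^1_{\rm loc}(\Omega)$, and $\mu$ has the stated form.

Along a subsequence, for a.e. $x$, the seminorms $s_{u_n}(x)$ converge to $s_u(x)$ in $L^2$ of the unit circle. Being seminorms, they then converge uniformly on it. By (P1), the continuity of $J$ and Fatou's lemma, $u$ is conformal.

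*Step 3: a comparison inequality.* Let $w\in W^{1,2}(S,X)$ and $\delta=\bar d(u,w)$. For fixed $\eta\in C_c^\infty(\Omega,[0,1])$, pass to the limit in (P2) with $w_n=w$. The term involving $|\nabla\bar d(u_n,w)|^2$ is lower semicontinuous, and the other terms converge by Step 2. Then let $\eta\to1$ with $\int|\nabla\eta|^2\to0$. We obtain
$$E(u)+c_1\int_S|\nabla\delta|^2\le E(w)+C_1\int_S\delta^2e(u).\tag{9}$$

*Step 4: regularity and minimality.* Let $x$ be any point of $S$, possibly an atom or a point of $Z$. Choose a coordinate disc $D$ about $x$ with
$$\overline D\setminus\{x\}\subset\Omega,\qquad E(u,D)\le\min\big(\varepsilon_0,\ c_1/(C_1C_2)\big).$$
For a round disc $D'\subset D$, the set $D'\setminus\{x\}$ is conformally a disc or $(-\infty,0)\times S^1$. So (7) gives
$$\int\chi^2e(u)\le C_2\,E(u,D')\int|\nabla\chi|^2\tag{10}$$
for $\chi\in C_c^\infty(D'\setminus\{x\})$. By zero capacity and Fatou's lemma, (10) holds for all $\chi\in W^{1,2}_0(D')$.

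Take $\chi$ to be a logarithmic cutoff. This gives $\lambda\in(0,1)$, depending only on $C_2$, such that the concentric disc $\lambda D'$ satisfies $E(u,\lambda D')\le\frac12E(u,D')$. Morrey's Dirichlet growth theorem, applied uniformly to the functions $d(q,u)$, shows that $u$ has a Hölder continuous representative.

Finally, let $w$ be a Sobolev map on $D$ with the same trace as $u$, and extend it by $u$. Then $\delta\in W^{1,2}_0(D)$, and (10) gives $C_1\int\delta^2e(u)\le c_1\int|\nabla\delta|^2$. By (9), $E(u,D)\le E(w,D)$. So $u$ is harmonic. ∎

## 7. Proof of Theorem B

Write $\nu(u)=u_*(e(u)\,dA)$. This is a measure on $X$ of total mass $E(u)$.

**Cutting.** In the setting of Proposition 6.1, fix conformal coordinates at the atoms and at the points of $Z$. Let $S(r)$ be the complement of the discs of radius $r$ about these points. For fixed small $r$, we have $\nu(u_n|_{S(r)})\rightharpoonup\nu(u|_{S(r)})$. Choose $r_n\to0$ so slowly that $S(r_n^2)$ lies in the domain of $u_n$, and
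$$\nu(u_n|_{S(r_n)})\rightharpoonup\nu(u),\qquad E\big(u_n,S(r_n^2)\setminus S(r_n)\big)\to0 .$$
Removing $S(r_n)$ accounts for exactly the measure $\nu(u)$. The pieces left over will be almost minimal sequences of two types:

- **Discs:** maps on the unit disc with $\lim E(u_n)\ge\varepsilon_0$, whose energy outside each neighbourhood of $0$ tends to zero.
- **Necks:** maps on $(0,T_n)\times S^1$, with $T_n\to\infty$, whose energy within each fixed distance of the ends tends to zero.

In particular, each atom leaves a disc, after rescaling.

**Lemma 7.1.** *For a disc or a neck, a subsequence of $\nu(u_n)$ converges to a finite, possibly empty, sum $\sum\nu(v_i)$, where the $v_i$ are nonconstant minimal spheres.*

*Proof.* We pass to subsequences freely, and use induction on an integer $k$ with $\lim E(u_n)<k\varepsilon_0$. The case $k=0$ is vacuous. At each stage we treat discs first.

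*Discs.* Choose $\lambda_n$ with
$$\max_{|z|\le1/2}E\big(u_n,D(z,\lambda_n)\big)=\varepsilon_0/2,$$
and let $z_n$ attain the maximum. Then $\lambda_n\to0$ and $z_n\to0$. Apply Proposition 6.1 on $\mathbb C$ to the maps $u_n(z_n+\lambda_nz)$.

The limit measure is nonzero, and gives each open unit disc mass at most $\varepsilon_0/2$. So it has no atoms, and the limit map is a minimal sphere of energy at least $\varepsilon_0$. Discard the complement of $D(z_n,1/2)$, whose energy tends to zero. Cutting then leaves one neck, with limit energy less than $(k-1)\varepsilon_0$. The induction hypothesis applies to it.

*Necks.* Suppose first that $\sup_tE(u_n,(t,t+1)\times S^1)\to0$. We claim that $E(u_n)\to0$.

Otherwise, for some fixed $0<m\le\varepsilon_0/3$, there are three consecutive subcylinders, each of energy $m$. Their lengths tend to infinity. So on their union there are admissible cutoffs $\chi_n$, equal to $1$ on the middle one, with $\int|\nabla\chi_n|^2\to0$. Then (6) gives $m=0$, a contradiction.

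In the remaining case, some unit subcylinders have energy bounded away from zero. Their distances to the ends tend to infinity. Translate them to the origin, and apply Proposition 6.1 on $\mathbb R\times S^1$. The limit measure has mass at least $\varepsilon_0$.

Cutting removes a minimal sphere, possibly constant. It leaves finitely many discs, of limit energy less than $k\varepsilon_0$, and two necks, of limit energy less than $(k-1)\varepsilon_0$. All of these have already been treated. ∎

Now let $u_n:(\Sigma,g_n)\to X$ be the sequence of Proposition 4.3. We use Deligne–Mumford compactness in plumbing coordinates [ACG, HK], adding marked points if $\gamma\le1$. After passing to a subsequence, it provides:

- a closed, possibly disconnected, Riemann surface $S$ of total genus at most $\gamma$;
- finitely many pairs of disjoint coordinate discs $\{|z_i|<1\}$, $\{|z_i'|<1\}$ in $S$;
- conformal structures $j_n$ on $S$ that converge smoothly to the given one and agree with it on these discs;
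- nonzero complex numbers $t_{i,n}\to0$.

The surface $(\Sigma,g_n)$ is conformally obtained from $(S,j_n)$ by deleting the discs of radius $|t_{i,n}|$ and identifying the remaining annuli by $z_iz_i'=t_{i,n}$.

Let $Z$ be the set of centres of the discs. Restrict $u_n$ to the complement in $S$ of the closed discs of radius $|t_{i,n}|^{1/2}$. The restrictions are almost minimal for the limiting conformal structure, so Proposition 6.1 gives a minimal surface $u:S\to X$.

Cutting leaves one disc for each atom, and one neck $\{|t_{i,n}|/r_n<|z_i|<r_n\}$ for each $i$. By Lemma 7.1,
$$\nu(u_n)\rightharpoonup\nu(u)+\sum\nu(v_i)$$
for finitely many minimal spheres $v_i$. Discard the components of $S$ on which $u$ is constant. By (P1) and conformality, we may replace energy measures by area measures. Since $X$ is compact, the total masses converge as well, and $A(u_n)\to W$. This proves Theorem B. ∎

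## 8. Proofs of Theorems A and C

Let $f:S^k\to X$ be Lipschitz and not null-homotopic, with $k\ge2$. View $S^k\subset\mathbb R^{k-2}\times\mathbb R^3$, and put
$$P=\{(y,r)\in\mathbb R^{k-2}\times[0,\infty):|y|^2+r^2=1\},\qquad Q=P\cap\{r=0\}.$$
This pair is bi-Lipschitz equivalent to a simplex and its boundary. Let $\Sigma=S^2$ and $F^0((y,r),x)=f(y,rx)$. The boundary slices are constant, so $W_Q=0$.

**Lemma 8.1.** *This family has width $W>0$.*

*Proof.* Suppose $W=0$. For any $\varepsilon>0$, Lemma 3.1 gives $u\in\Pi$ and metrics $g_p$ such that each slice has either $E(u_p,g_p)\le\varepsilon$ or image of diameter at most $\varepsilon$. The normalized conformal maps $\phi_p:S^2\to(S^2,g_p)$ depend continuously on $p$ in the uniform topology [AB].

Embed $X$ isometrically in a Banach space. For $y$ in the open ball $B^3$, let $H(p,y)$ be the mean over $S^2$ of $u_p\circ\phi_p\circ M$, where $M$ is any Möbius transformation of the ball with $M(0)=y$. This is the hyperbolic Poisson extension. It is continuous on $P\times\overline B^3$, with boundary values $u_p\circ\phi_p$. By conformal invariance and the Poincaré inequality, or by the diameter bound,
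$$\operatorname{dist}(H,X)\le C\sqrt\varepsilon.$$

Precompose $H(p,\cdot)$ with the radial extension of $\phi_p^{-1}$. Now $H=u$ on $P\times S^2$, and $H$ is constant on $\{q\}\times\overline B^3$ for each $q\in Q$. For small $\varepsilon$, Lemma 2.3(a) shows that the restriction of $H$ to $\partial(P\times\overline B^3)$ is null-homotopic in $X$.

Since $u\in\Pi$, this restriction is homotopic to $f\circ\Theta$, where $\Theta((y,r),x)=(y,rx)$. The map $\Theta:\partial(P\times\overline B^3)\to S^k$ has degree $\pm1$. So $f$ is null-homotopic, a contradiction. ∎

**Proof of Theorem A.** By Lemma 2.3(a), a nontrivial class in $\pi_k(X)$ has a Lipschitz representative. Apply Lemma 8.1, and then Theorem B with $\gamma=0$. ∎

**Proof of Theorem C.** If $f$ has 2-dilation $D$, then $0<W\le4\pi D$. Theorem B gives a nonconstant minimal sphere $v$ with $A(v)\le4\pi D$. It is Lipschitz by [B1]. Write $s_v^2=\lambda\,g_{S^2}$.

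Mese [Me] proved that the conformal factor $\lambda_0$ of a nonconstant conformal energy minimizing disc in a CAT(1) space has locally integrable logarithm and satisfies $\Delta\log\lambda_0\ge-2\lambda_0$ weakly, in flat coordinates. By connectedness, $v$ is then nowhere locally constant, and on the round sphere
$$\Delta\log\lambda\ge2-2\lambda .$$
Integrating gives $A(v)\ge4\pi$, so $D\ge1$.

Suppose $D=1$. Then $A(v)=4\pi$, and the differential inequality is an equality. By elliptic regularity, $\lambda g_{S^2}$ is a smooth metric of curvature $1$. After a Möbius transformation, $\lambda\equiv1$, so $v$ is 1-Lipschitz.

Fix $x_0\in S^2$ and put $r=d(v(x_0),v)$. Work on a disc about $x_0$ on which $v$ minimizes energy, with a small radius independent of $x_0$. Given a test function $\phi\ge0$, let $v_t$ be the point on the geodesic from $v(x_0)$ to $v$ at distance $r_t=r-t\phi\sin r$ from $v(x_0)$. Triangle comparison gives, a.e. on $\{r>0\}$,
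$$s_{v_t}^2\le dr_t^2+\frac{\sin^2r_t}{\sin^2r}\,(s_v^2-dr^2).$$
Both metric differentials vanish a.e. on $\{r=0\}$. At $t=0$, the right side equals $s_v^2$ and has derivative $2\,d(\cos r)\,d\phi-2\phi\cos r\,s_v^2$. Minimality therefore gives $\Delta\cos r\le-2\cos r$ weakly.

The function $\cos d_{S^2}(x_0,\cdot)$ satisfies the corresponding equality. Hence $\cos r-\cos d_{S^2}(x_0,\cdot)$ is nonnegative and superharmonic, and it vanishes at $x_0$. By the strong maximum principle it vanishes on the disc. So $v$ preserves all sufficiently small distances. ∎

## 9. Proof of Theorem D

**A smooth model.** Let $h_0=dt^2+\varphi(t)^2g_{S^2}$, for $|t|\le T+2$, be a smooth metric on $S^3$. Here $\varphi$ is even, $\varphi=1$ on $[-T,T]$, and $\varphi'<0$ on $(T,T+2]$. Fix the shape of the two caps and take $T$ large.

Consider a nonconstant $h_0$-harmonic sphere of energy at most $5\pi$. By the monotonicity formula, its diameter is bounded independently of $T$. So it misses one cap, say $\{t<-T\}$. Outside that cap, the function $\int_t^{T+2}\varphi$ has Hessian $-\varphi'h_0\ge0$. By the maximum principle, the sphere lies in a slice with $|t|\le T$. It is therefore a conformal diffeomorphism onto that slice, and has energy $4\pi$.

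**The perturbation.** For $r>0$, let $q_r$ be the Jacobian of the map $z\mapsto z/\lambda$ on $S^2=\mathbb C\cup\{\infty\}$, where $\lambda=r^{1/4}$:
$$q_r(z)=\frac{\lambda^2(1+|z|^2)^2}{(\lambda^2+|z|^2)^2}.$$
The function $rq_r(z)$ increases in $r$. For $r\le1$ we have $q_r\le r^{-1/2}$ and $|\nabla q_r|\le Cr^{-3/4}$. So
$$V(z,t)=\int_0^{|t|}r\,q_r(z)\,dr$$
is a $C^1$ function. Let $\chi(t)$ be an even smooth cutoff, equal to $1$ for $|t|\le T+\frac12$ and to $0$ for $|t|\ge T+1$. Put
$$h_\varepsilon=dt^2+\Lambda\,g_{S^2},\qquad\Lambda=\varphi^2(1-\varepsilon\chi V).$$
Then $h_\varepsilon\to h_0$ in $C^1$. For small $\varepsilon>0$, we have $t\,\partial_t\Lambda<0$ whenever $0<|t|<T+2$.

The slices have area at most $4\pi$. Their width is positive, by Lemma 8.1 for $h_0$ and bi-Lipschitz equivalence.

**Nonexistence.** Suppose that, along a sequence $\varepsilon\to0$, there are nonconstant $h_\varepsilon$-harmonic spheres $u_\varepsilon$ of energy at most $5\pi$. In a fixed embedding of $S^3$, they are continuous weak solutions of systems $\Delta u=B_\varepsilon(u)(\nabla u,\nabla u)$, where $B_\varepsilon\to B_0$ uniformly. Such solutions lie in $W^{2,p}$ for all finite $p$ [Gi]. The small energy estimate and the energy gap of [SU] use only $|\Delta u|\le C|\nabla u|^2$, so they hold uniformly in $\varepsilon$.

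Precompose with Möbius transformations so that the energy measures have barycentre $0\in\mathbb R^3$. A concentration point would carry an $h_0$-harmonic bubble of energy $4\pi$. This is more than half the total mass, which contradicts the normalization. So a subsequence converges in $C^1$ to a nonconstant $h_0$-harmonic sphere.

Thus, for small $\varepsilon$, we can write $u_\varepsilon=(\psi,\tau)$, where $\psi$ is a uniformly bi-Lipschitz diffeomorphism of $S^2$ and the height $\tau$ has oscillation tending to zero. Rotate the domain so that $\psi(0)=0$. The height satisfies
$$\Delta\tau=\partial_t\Lambda(\psi,\tau)\,e(\psi).$$
Integrating shows that $\tau$ vanishes somewhere. Hence $a:=\max|\tau|\le\operatorname{osc}\tau$.

Suppose $a>0$. The function $q_a$ is comparable to $\lambda^2/(\lambda^2+d_{S^2}(0,\cdot)^2)^2$, where $\lambda=a^{1/4}$. By the monotonicity of $rq_r$ and the bi-Lipschitz bound,
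$$|\Delta\tau|\le C\varepsilon a\,q_a\circ\psi\le C'\varepsilon a\,q_a .$$
By conformal covariance, the function $z\mapsto\tau(\lambda z)$ has Laplacian bounded by $C'\varepsilon a$ on the round sphere. So $a\le\operatorname{osc}\tau\le C''\varepsilon a$, which is impossible for small $\varepsilon$. Therefore $\tau\equiv0$.

But $(\psi,0)$ does not minimize energy on any disc $D$ containing $0$. Choose a cutoff $\zeta$ supported in $D$, equal to $1$ near $0$, with $\int|\nabla\zeta|^2<4\pi\varepsilon$. We have $e(\psi)\ge J(\psi)$, and the measures $q_r\,dA$ converge to a point mass $4\pi$ at $0$ as $r\to0$. Hence, as $b\to0^+$,
$$E(\psi,b\zeta)-E(\psi,0)\le\frac{b^2}2\Big(\int|\nabla\zeta|^2-4\pi\varepsilon+o(1)\Big)<0 .$$
This contradiction proves Theorem D for $h_\varepsilon$ with $\varepsilon$ small. ∎

## References

[AB] L. Ahlfors, L. Bers, *Riemann's mapping theorem for variable metrics*, Ann. of Math. 72 (1960).

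[ACG] E. Arbarello, M. Cornalba, P. Griffiths, *Geometry of Algebraic Curves II*, Springer, 2011.

[B1] C. Breiner, A. Fraser, L.-H. Huang, C. Mese, P. Sargent, Y. Zhang, *Regularity of harmonic maps from polyhedra to CAT(1) spaces*, arXiv:1610.07829.

[B2] C. Breiner, A. Fraser, L.-H. Huang, C. Mese, P. Sargent, Y. Zhang, *Existence of harmonic maps into CAT(1) spaces*, arXiv:1701.02350.

[BL] C. Breiner, S. Lakzian, *Bubble tree convergence for harmonic maps into compact locally CAT(1) spaces*, arXiv preprint, 2018.

[CM] T. Colding, W. Minicozzi, *Width and finite extinction time of Ricci flow*, Geom. Topol. 12 (2008).

[Gi] M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton, 1983.

[Gr] M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983).

[HK] J. Hubbard, S. Koch, *An analytic construction of the Deligne–Mumford compactification of the moduli space of curves*, J. Differential Geom. 98 (2014).

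[HKST] J. Heinonen, P. Koskela, N. Shanmugalingam, J. Tyson, *Sobolev Spaces on Metric Measure Spaces*, Cambridge, 2015.

[J] J. Jost, *Two-Dimensional Geometric Variational Problems*, Wiley, 1991.

[KS] N. Korevaar, R. Schoen, *Sobolev spaces and harmonic maps for metric space targets*, Comm. Anal. Geom. 1 (1993).

[LTW] M.-C. Lee, L.-F. Tam, J. Wan, *Rigidity of area non-increasing maps*, arXiv:2312.10940.

[LW] A. Lytchak, S. Wenger, *Area minimizing discs in metric spaces*, Arch. Ration. Mech. Anal. 223 (2017).

[Me] C. Mese, *The curvature of minimal surfaces in singular spaces*, Comm. Anal. Geom. 9 (2001).

[MVW] D. Meier, N. Vikman, S. Wenger, *Energy minimizing harmonic 2-spheres in metric spaces*, arXiv:2503.08553.

[PR] A. Pigati, T. Rivière, *A proof of the multiplicity one conjecture for min-max minimal surfaces in arbitrary codimension*, Duke Math. J. 169 (2020).

[Re] Yu. G. Reshetnyak, *Inextensible mappings in a space of curvature no greater than K*, Siberian Math. J. 9 (1968).

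[Ri] T. Rivière, *A viscosity method in the min-max theory of minimal surfaces*, Publ. Math. IHÉS 126 (2017).

[SU] J. Sacks, K. Uhlenbeck, *The existence of minimal immersions of 2-spheres*, Ann. of Math. 113 (1981).

[TW] M.-P. Tsui, M.-T. Wang, *Mean curvature flows and isotopy of maps between spheres*, Comm. Pure Appl. Math. 57 (2004).

[Z] X. Zhou, *On the existence of min-max minimal surface of genus g ≥ 2*, arXiv:1111.6206.
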